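\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\LCSP}{\#\mathrm{LCSP}_d(\Gamma)}
\newcommand{\BIS}{\#\mathrm{BIS}}
\newcommand{\SAT}{\#\mathrm{SAT}}
\newcommand{\AP}{\leq_{\mathrm{AP}}}
\newcommand{\APeq}{\equiv_{\mathrm{AP}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}

\title[Approximating Bounded-Degree \#CSP with Lists]{The Complexity of Approximating Bounded-Degree \#CSP with Lists on Any Finite Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study approximate counting for constraint satisfaction problems in which every variable has a list of permitted values and occurs at most $d$ times. On the Boolean domain, lists amount to the two constant relations. We prove a trichotomy for every finite domain, every constraint language and every $d\geq 3$: the problem has an FPRAS, or is equivalent to counting independent sets in bipartite graphs, or is equivalent to $\SAT$. For $d\geq 6$, the classification is decidable and independent of $d$, and the first case is solvable exactly in polynomial time. For $d=3,4,5$, it depends on whether the covariance matrices of certain gadgets have bounded norm.
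\end{abstract}

\maketitle

\section{Introduction}

A constraint satisfaction problem (CSP) asks for an assignment of values from a finite domain $D$ to some variables, such that given tuples of variables lie in given relations. We take the relations from a fixed language $\Gamma$, let the input give each variable a list of permitted values, and allow each variable to occur at most $d$ times. Independent sets and list colourings of bounded-degree graphs are familiar examples. We ask when the number of solutions can be approximated efficiently.

\subsection{Decision CSP}

Schaefer \cite{Sch} classified the decision problem on the Boolean domain. Bulatov \cite{Bul11} did so on every finite domain when lists are available, which is called the \emph{conservative} case. For Boolean languages with constants, Dalmau and Ford \cite{DF} showed that a degree bound $d\geq3$ does not change the complexity.

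\subsection{Counting CSP}

Exact counting is always in $\mathbf{FP}$ or $\#\mathbf{P}$-complete. This was proved by Creignou and Hermann \cite{CH} for the Boolean domain, and by Bulatov \cite{Bul13} and Dyer and Richerby \cite{DR} in general. The tractable cases are few, which motivates approximation.

\subsection{Approximate counting}

Dyer, Goldberg and Jerrum \cite{DGJ} showed that every Boolean counting CSP is in $\mathbf{FP}$, or is equivalent to $\BIS$ (counting independent sets in bipartite graphs), or is equivalent to $\SAT$. Dyer, Goldberg, Jalsenius and Richerby \cite{DGJR10} obtained the corresponding trichotomy for Boolean languages with constants when $d\geq25$, and lowered this to $d\geq 6$ in \cite{DGJR12} using Sly's theorem \cite{Sly}. Below six there are non-trivial approximation algorithms, such as those of Weitz \cite{Wei} for independent sets and of Liu and Lu \cite{LL} for monotone CNF formulae.

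On larger domains, Galanis, Goldberg and Jerrum \cite{GGJ} proved the trichotomy for a single symmetric binary relation with lists and $d\geq6$, leaving $d=3,4,5$ partly open. Chen et al.\ \cite{Chen} treated general languages, but without a degree bound and with all unary \emph{weights} available. They obtained a full trichotomy for arity two.

\subsection{Our result}

Theorem~\ref{thm:main} gives a trichotomy for all finite domains, all arities and all $d\geq3$: the problem has an FPRAS, is $\BIS$-equivalent or is $\SAT$-equivalent. Corollary~\ref{cor:six} makes it explicit for $d\geq 6$. Thus the main theorem of \cite{DGJR10,DGJR12} is extended in both its domain and its degree bound. We do not treat $d=2$, and we do not know whether our criterion is decidable for $d=3,4,5$.

The proof groups the two-element subsets of $D$ into families and reduces each instance to instances involving one family. In a non-trivial family, we ask how strongly variables with unused occurrences can be correlated. If there is no bound, we build a gadget with two phases, which simulates equality well enough for hardness. If there is a bound, a Markov chain converges in polynomial time.

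Several ingredients have precedents. Simulating equality is the method of \cite{DGJR10}. Graphs on pairs of values appear in work on optimization \cite{HR,Tak,KZ}, our decomposition follows Gallai's modular decomposition \cite{Gal}, and path gadgets of determinant $-1$ come from \cite{GGJ}. Phase gadgets are due to Sly \cite{Sly} and were used for $\BIS$ by Cai et al.\ \cite{Cai}. Bounding a second moment by a multiplicative norm is an idea of \cite{GSV}, and fields are implemented by contracting maps in \cite{BGGS}. The sampling argument is in the spirit of spectral independence \cite{ALO} and localization schemes \cite{CE}.

\section{Preliminaries}

\subsection{Basic notation}

Tuples are functions on a finite set of coordinates. The \emph{box} spanned by $\sigma,\tau,\dots$ is $\prod_v\{\sigma(v),\tau(v),\dots\}$. We write $\sigma[\tau;X]$ for the tuple equal to $\tau$ on $X$ and to $\sigma$ elsewhere. An \emph{atom} of a relation is a pair of distinct tuples of the relation whose box contains no third one. Its \emph{support} is the set of coordinates where they differ. By induction on Hamming distance, any two tuples of a relation are joined by a walk of atoms that changes no coordinate twice.

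\subsection{Constraint satisfaction problems with lists}

Let $\Gamma$ be a finite set of relations on $D$. An \emph{instance} $I$ has variables, constraints from $\Gamma$, and a list $L(v)\subseteq D$ for each variable. The \emph{degree} of a variable is its number of occurrences in constraints; lists do not count. The problem $\LCSP$ asks for the number $Z(I)$ of solutions of an instance of degree at most $d$. To \emph{pin} a variable is to give it a singleton list. A pinned variable can be replaced by one copy per occurrence so, for $D=\{0,1\}$ and $d\geq2$, this is the problem studied in \cite{DGJR10}. A value is \emph{feasible} for a variable if some solution uses it.

A \emph{gadget} is an instance with some distinct variables as \emph{terminals}. Its function $F$ counts the solutions with given values at the terminals. The gadget \emph{defines} the support of $F$, and \emph{realizes} it if $F\leq1$. Definable relations are closed under projection, composition and restriction to sub-lists. A gadget is \emph{thin} if it has degree at most three and its terminals have degree at most one. Joining binary thin gadgets end to end gives a thin gadget and multiplies their matrices. A \emph{one-constraint gadget} has a single constraint, on distinct variables.

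Throughout, $d\geq3$. Implied constants may depend on $\Gamma$ and $d$.

\subsection{Approximation complexity}

An FPRAS approximates a function within a factor $e^{\pm\epsilon}$, with probability at least $3/4$, in time polynomial in the input size and $1/\epsilon$. We write $\AP$ and $\APeq$ for the approximation-preserving reductions of \cite{DGGJ}. We use the following results.
\begin{enumerate}
\item[(A)] Every function in $\#\mathbf P$ is AP-reducible to $\SAT$. Conversely, $\SAT\AP f$ if an approximation oracle for $f$ solves an $\mathbf{NP}$-hard problem in randomized polynomial time \cite{DGGJ,VV}. \textsc{Max-Cut} is $\mathbf{NP}$-hard on graphs of maximum degree three \cite{Yan}.
\item[(B)] Counting the solutions of a system of Boolean implications, with or without pins, is $\BIS$-equivalent \cite{DGGJ,DGJ}.
\item[(C)] The decision problem with lists is in $\mathbf P$ unless all polymorphisms of $\Gamma$ and the lists restrict to projections on some two-element set $P$ \cite{Bul11}. In that case, by the usual Galois correspondence, disequality on $P$ and every three-element subset of $P^2$ are definable.
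\item[(D)] There are constants $0<p^-<p^+<1$ with the following property \cite[Theorem~2.1]{Sly}. For arbitrarily large $t$, some bipartite graph of maximum degree six has $t$ vertices of degree at most five, all on one side, whose occupation pattern in a uniform independent set has law within a factor two of a mixture of $\mathrm{Ber}(p^+)^{\otimes t}$ and $\mathrm{Ber}(p^-)^{\otimes t}$. Both mixture weights are at least $t^{-O(1)}$.
\end{enumerate}

\section{Classes of relations}

Let $\sigma,\tau$ be tuples of a relation $R$, differing at coordinates $u\neq v$. We say that $u$ \emph{forces} $v$ if, for some sub-box of the box they span, the projection onto $(u,v)$ of the tuples of $R$ in that sub-box contains $\sigma(u)\sigma(v)$ and $\tau(u)\tau(v)$, but not $\tau(u)\sigma(v)$.

\begin{lemma}\label{lem:hybrid}
If $X$ is closed under forcing, then $\sigma[\tau;X]\in R$.
\end{lemma}
\begin{proof}
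Work in the box and suppose that $\rho=\sigma[\tau;X]\notin R$. Take a minimal set $W$ such that $\rho|_W$ extends to no tuple of $R$. It contains some $u$ with $\rho(u)\neq\sigma(u)$ and some $v$ with $\rho(v)\neq\tau(v)$. Pin $W\setminus\{u,v\}$ according to $\rho$. By minimality, $u\in X$ forces $v\notin X$.
\end{proof}

A \emph{pair} is a two-element subset of $D$, and an \emph{arc} is an ordered pair of distinct values. Write $(a,b)\Rightarrow(a',b')$ if some definable relation contains $aa'$ and $bb'$ but not $ba'$. This relation is transitive, and it is equivalent to $(b',a')\Rightarrow(b,a)$. Let $\approx$ be the equivalence relation that it generates.

\begin{lemma}\label{lem:thin}
If $(a,b)\Rightarrow(a',b')$, then some chain of one-constraint gadgets has $F(a,a')=F(b,b')=1$ and $F(b,a')=0$. Hence, if $(a,b)\approx(a',b')$, some thin gadget has determinant~$1$ when its rows and columns are ordered in this way.
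\end{lemma}
\begin{proof}
Let $\sigma,\tau$ be solutions of a defining gadget that give $aa'$ and $bb'$. Let $X$ be the set of variables reachable from the first terminal by forcing within single constraints. By Lemma~\ref{lem:hybrid}, $\sigma[\tau;X]$ is a solution, so $X$ contains the second terminal. For each step of a path between the terminals, take two tuples that witness the diagonal entries and are as close as possible, and restrict to their box. The diagonal entries become~$1$. The product of these triangular matrices has the required form.
\end{proof}

Two pairs are in the same \emph{family} if they have $\approx$-equivalent orientations. A family is \emph{invertible} if $(a,b)\approx(b,a)$ for one, and hence all, of its pairs. We need three kinds of relation.
\begin{itemize}
\item A \emph{corner} is a three-element subset of $P\times P'$, for pairs $P$ and $P'$. After renaming values, it is NAND.
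\item A \emph{parity relation} is $x_1\oplus x_2\oplus x_3=1$ on a product of three pairs, each identified with $\{0,1\}$.
\item A \emph{fork} at $\{a,b\}$ is a relation $\{ac,ac',be\}$ with $c,c',e$ distinct.
\end{itemize}
The pairs in a definable corner or parity relation lie in one family. A family is \emph{rectangular} if it has no definable corner. In that case, the gadgets of Lemma~\ref{lem:thin} realize bijections between its pairs. A family is \emph{unbalanced} if it is rectangular and has both a definable parity relation and a definable fork.

When a variable $x$ is understood, $N_y(a)$ is the set of values of $y$ in solutions with $x=a$. If $\{a,b\}$ lies in a rectangular family, then $N_y(a)$ and $N_y(b)$ are equal or disjoint.

\begin{lemma}\label{lem:ratio}
Let $\{a,b\}$ lie in a rectangular family that is not unbalanced, and let both values be feasible for $x$ in $I$. Then $Z(I\mid x=a)/Z(I\mid x=b)$ is $1$ if the family has no fork. Otherwise, it is $Z(I_a)/Z(I_b)$, where $I_a$ and $I_b$ are obtained by shrinking every non-singleton list and can be found using a decision algorithm.
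\end{lemma}
\begin{proof}
Suppose there is no fork. If some $N_y(a)=N_y(b)$ has two or more elements, split on the value of $y$ and use induction. Otherwise, all these sets are singletons and both counts are~$1$.

Now suppose there is no parity relation. Restrict $x$ to $\{a,b\}$, and let $U$ be the set of variables $y$, including $x$, with $N_y(a)\cap N_y(b)=\emptyset$. We claim that an assignment outside $U$ that extends with $x=a$ also extends with $x=b$. If not, take a minimal failing partial assignment. It has at least two variables; pin all but two, $y$ and $z$. By minimality, after restricting to pairs and renaming, the projection onto $(x,y,z)$ contains $100$, $010$ and $001$, but not $000$. Pinning one coordinate shows that the three pairs are in one family. As there is no corner, $110$, $101$ and $011$ are absent. Projecting onto $(x,y)$ then shows that $111$ is present. This is a parity relation, a contradiction.

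Let $\sigma,\sigma'$ be solutions, with $\sigma(x)=a$, say. Restricting each $y\in U$ to $\{\sigma(y)\}\cup N_y(b)$ preserves $U$ and the solutions with $x=b$. The claim, applied before and after this restriction, shows that $\sigma'[\sigma;U]$ is a solution. So the solution set is a product over $U$ and its complement. To form $I_a$, restrict each $y\in U$ to $N_y(a)$ and pin the other variables to a solution. Form $I_b$ likewise.
\end{proof}

\begin{lemma}\label{lem:mono}
Let $\{0,1\}$ lie in a non-invertible family. In any instance, with any positive unary weights, variables with list $\{0,1\}$ have non-negative covariance. Hence the probability that one of them is $1$ increases with the values to which others are pinned.
\end{lemma}
\begin{proof}
Order every pair of the family consistently with $(0,1)$. Draw two independent solutions $\sigma,\tau$ and condition on all the sets $\{\sigma(v),\tau(v)\}$. Then $\sigma$ is uniform among the tuples of the box such that both they and their complements are solutions. By Lemma~\ref{lem:hybrid}, the projection of this set onto the coordinates whose pairs are in the family is uniform, and is closed under minimum, maximum and complement. It is thus a Boolean algebra, so any two of its coordinates are equal or independent. Hence $\E[(\sigma(x)-\tau(x))(\sigma(y)-\tau(y))]\geq0$.
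\end{proof}

\section{Simulating equality}

\subsection{Exact simulation}

Call $\{a,b\}$ \emph{copyable} if $(a,b)\Rightarrow(a,b)$. Both sides of a definable bijection between pairs are copyable. A variable whose list is a copyable pair may be given any degree: use one copy per occurrence, and join the copies in a cycle by the gadget of Lemma~\ref{lem:thin}. This preserves the number of solutions.

If a thin gadget defines equality on $L(v)$, we can \emph{split} $v$ into a path of copies of degree at most three, one of which has degree one. This preserves definability, and it preserves counts if the gadget realizes equality. To find such gadgets, fix an occurrence of $v$ in a constraint $R$. Let $R_a$ be the set of tuples on the other positions, within their lists, that $R$ allows together with $a$. Two copies of $R$ sharing the other positions form a thin gadget that defines
\[E_R=\{ab: R_a\cap R_b\neq\emptyset\}.\]

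\begin{lemma}\label{lem:sections}
If no one-constraint gadget defines a corner with side $\{a,b\}$, then $R_a$ and $R_b$ are equal or disjoint.
\end{lemma}
\begin{proof}
Otherwise take, say, $u\in R_a\cap R_b$ and $u'\in R_a\setminus R_b$ as close as possible, and restrict to their box. Then $R_a=\{u,u'\}$. If $R_b=\{u\}$, any position where $u$ and $u'$ differ gives a corner. If $R_b$ contains another tuple $u''$, pin a position where $u''$ agrees with $u$ but not with $u'$. Now $R_a=\{u\}$, and any position where $u$ and $u''$ differ gives a corner.
\end{proof}

Suppose that the lists of a gadget are minimal subject to defining a given relation. Then each value of each non-terminal variable \emph{owns} a tuple of the relation, meaning that the tuple arises only from solutions using that value.

\begin{lemma}\label{lem:corner}
Every non-rectangular family $\cP$ has a corner that is realized by a thin gadget.
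\end{lemma}
\begin{proof}
Given a gadget that defines a corner in $\cP$, shrink its lists as far as possible so that some two variables still define one, say $\{00,01,10\}$. Then there are exactly three solutions. For suppose that two solutions give the same tuple $\theta$ and differ at $z$. Then $z$ has two values, which own the other two tuples. One of those tuples agrees with $\theta$ at a terminal. Pinning that terminal leaves a corner on $z$ and the other terminal, contradicting minimality.

We are therefore done if a one-constraint gadget defines a corner in $\cP$. Assume that none does. Then the chains of Lemma~\ref{lem:thin} realize bijections in $\cP$, so thin gadgets realize equality on each of its pairs. It suffices to define a corner in $\cP$ in degree three, since we can then shrink the lists and split the terminals.

Take a minimal gadget as above. Any two of its three solutions differ at a terminal, so every pair inside a list is in $\cP$. Variables with two values can be split. If $v$ has three values, each $E_R$ at $v$ is an equivalence relation, by Lemma~\ref{lem:sections}. No two values are equivalent in all of them, as that would give a fourth solution. If some $E_R$ is equality, split $v$. Otherwise two of them have classes $12|3$ and $1|23$, and their composition defines a corner on $\{1,3\}^2$ in degree two.
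\end{proof}

\begin{proposition}\label{prop:unbalanced}
If there is an unbalanced family $\cP$, then $\SAT\AP\LCSP$.
\end{proposition}
\begin{proof}
All pairs of $\cP$ are copyable, and thin gadgets realize equality on them. Take a gadget with minimal lists that defines a parity relation. No value of a non-terminal variable owns exactly one tuple, since deleting it would leave a corner. So every unpinned variable has two values, each owning two tuples, and is in bijection with a terminal. Hence the gadget realizes the relation, and all its unpinned variables are copyable.

Next take a gadget with minimal lists that defines a fork $\{ac,ac',be\}$, with first terminal $x$. If $N_v(a)=N_v(b)$ has two or more values, they own $ac$ and $ac'$, and deleting $c'$ gives a corner on $(x,v)$. So each unpinned variable $v$ has $N_v(b)=\{h\}$, and $N_v(a)$ is $\{g\}$ or $\{g,g'\}$, with $\{g,h\},\{g',h\}\in\cP$. In the first case, split $v$. In the second, some occurrence has $R_g\neq R_h$, so these sets are disjoint. By Lemma~\ref{lem:sections}, $R_{g'}$ meets at most one of them. If it meets neither, $E_R$ is equality and we split $v$. If it meets one, $E_R$ restricts to a fork at $\{g,h\}$. Either way, a fork in $\cP$ is definable in degree three.

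Restricting the second terminal of this fork to two values or to all three gives unequal positive counts at the first terminal. Using bijections, we obtain on one copyable pair a non-constant positive unary weight, parity and, by pinning, disequality. Weighting the third argument of parity gives a binary function with value $p$ on equal arguments and $p'>p>0$ on unequal ones. Placing polynomially many copies on each edge of a graph lets us read off its maximum cut from an approximation. Now apply~(A).
\end{proof}

\subsection{Sockets}

Fix a non-rectangular family $\cP$ and a thin realization of a corner on $P_0\times P_0'$. Name the values so that its matrix is $H=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$. Let $\phi$ be the golden ratio and $\lambda_*=2/(3\phi)$.

A \emph{network} is an instance of degree at most $d$ with some designated variables, called \emph{sockets}, that have list $P_0$ and degree at most one. Each socket $Y$ is weighted by $\lambda_*^Y$. It may also carry a \emph{field} $e^{gY}$ with $|g|\leq\kappa$, and at most one \emph{coupling} $e^{JYY'}$ with $J\in\cJ$. The constant $\kappa$ and the set $\cJ$ are given by the next lemma.

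\begin{lemma}\label{lem:fields}
There are $\kappa>0$ and $\cJ\subseteq[-\kappa,\kappa]$ such that every network with efficiently computable fields can be simulated by an instance of degree at most $d$, up to a known factor and relative error $\delta$, with overhead polynomial in $\log(1/\delta)$ and the values $\log(1/|J|)$. For every small $j>0$, the set $\cJ$ has a positive element of order $j$ and, if $\cP$ is invertible, a negative one.
\end{lemma}
\begin{proof}
Consider the ratios $F(1)/F(0)$ of thin unary gadgets formed by trees of copies of $H$. They include $1$ and are closed under $(r,r')\mapsto1/(1+rr')$, so they include $\frac12,\frac23,\frac45,\frac59$. The maps $r\mapsto1/(1+ar)$ for $a=1,\frac45,\frac23,\frac59$ have Lipschitz constant at most $\frac49$ on $[\frac12,1]$. They send $[\frac35,\frac34]$ onto
\[[\tfrac47,\tfrac58],\quad[\tfrac58,\tfrac{25}{37}],\quad[\tfrac23,\tfrac57],\quad[\tfrac{12}{17},\tfrac34],\]
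which cover it. By following preimages, every ratio in $[\frac35,\frac34]$ is obtained within $\delta$ by a gadget of size $O(\log(1/\delta))$. One free occurrence of each socket is used for this.

The other is used for a path with matrix $H^k$, $k$ even. This matrix is proportional to $e^{JYY'+hY+h'Y'}$, where $J=\Theta(\phi^{-2k})$ is positive and $e^h,e^{h'}\to1/\phi$. The difference from $1/\phi$ is corrected using the first occurrence. An uncoupled socket gets a long path with a free end. If $\cP$ is invertible, Lemma~\ref{lem:thin} gives a thin gadget $F$ on $P_0^2$ with determinant $-1$. Then $H^kFH^k$ has the same form, with $J=-\Theta(\phi^{-4k})$.
\end{proof}

One end of a coupling may also be a non-socket with list $P_0$ and a free occurrence. That variable then acquires a fixed positive unary weight.

\medskip\noindent\textbf{Definition.} The non-rectangular family $\cP$ is \emph{$d$-weak} if the covariance matrices of the sockets have bounded operator norm, over all satisfiable networks without fields or couplings. Otherwise it is \emph{$d$-strong}. We usually omit~$d$.\medskip

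For each pair $P\in\cP$, fix a thin gadget from $P$ to $P_0$ that has positive entries and non-zero determinant, by following Lemma~\ref{lem:thin} with $H^2$. With its far end as a socket, we call this a \emph{sensor}. Attaching it to a variable $x$ with list $P$ applies a positive weight $\varphi_P(x)$, and the conditional mean of the socket is a non-constant function of $x$. Thus, if $\cP$ is weak, variables carrying sensors, listed once per sensor and viewed as $0/1$ variables, also have covariance matrices of bounded norm.

\begin{lemma}\label{lem:weak}
If $d\geq6$, then $\cP$ is strong. If $\cP$ is weak, then the following hold.
\begin{enumerate}
\item[(i)] Each copyable pair of $\cP$ can be ordered as $a\succ b$ so that $Z(I\mid x=b)\leq Z(I\mid x=a)$ whenever $I$ has degree at most $d$ and $a$ is feasible for $x$. For some $w_0\in(0,1)$, every weight in $(0,w_0]$ on $b$, relative to $a$, can be approximated arbitrarily well.
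\item[(ii)] If $a\succ b$ and $(b,a)\Rightarrow(b',a')$, then $a'\succ b'$ and a thin gadget realizes $\{aa',bb'\}$.
\item[(iii)] No gadget of degree at most $d$ realizes a corner between two copyable pairs of $\cP$.
\end{enumerate}
\end{lemma}
\begin{proof}
The family is strong if, for arbitrarily large $t$, some $t$ sockets have law within a constant factor of an equal mixture of $\mathrm{Ber}(p)^{\otimes t}$ and $\mathrm{Ber}(p')^{\otimes t}$, for fixed $p\neq p'$. Indeed, their sum then has variance $\Omega(t^2)$. If $d\geq6$, build the graph of (D) from copies of $H$. Attach sensors to a small constant fraction of its distinguished vertices, and pin some of the others so as to balance the two mixture weights within a constant factor.

(i) Suppose that some instance strictly favours $a$ and another strictly favours $b$, with both values feasible in each. Attach $t$ sensors to one copyable variable, and balance its two values using copies of these instances. This shows that $\cP$ is strong. So only one value can be favoured. A sensor with a varying field gives an interval of weights, whose products cover some $(0,w_0]$.

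(ii) Take the gadget of Lemma~\ref{lem:thin} and sum over its second terminal. This gives $b$ weight $1+F(b,a')$ and $a$ weight $1$, so $F(b,a')=0$. The resulting bijection transfers a weight that strictly favours $a$ to one that favours $a'$.

(iii) Otherwise, use the corner to build $K_{t,t'}$ and put a sensor on each of the $t$ left vertices. In an independent set, one side is empty and the other is arbitrary. Choose $t'$ to balance these two alternatives within a factor two.
\end{proof}

\subsection{Simulation by phases}

In this subsection, $\cP$ is strong.

\begin{lemma}\label{lem:magnet}
There are algebraic constants $q_0,q\in(0,1)$, a constant $c\in(0,1]$ and a randomized polynomial-time construction of a network with $N$ sockets $Y_1,\dots,Y_N$, called outputs, that have no fields or couplings and satisfy the following. With probability $1-o(1/N)$ over the construction, $M=N^{-1}\sum_jY_j-q_0$ satisfies
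\begin{equation}\label{eq:mgf}
\log\E\, e^{gNM}=N\bigl(q|g|+O(|g|^{1+c}+N^{-1/3})\bigr)\qquad(|g|\leq1).
\end{equation}
Each output takes each value with probability $\Omega(1)$, conditional on all the other outputs.
\end{lemma}
\begin{proof}
Fix a positive $J\in\cJ$. Take a network whose sockets $X_1,\dots,X_m$ have a law $\mu$ with sufficiently large covariance norm, and give them fields $h\in[-J,0]^m$. Take $N$ left and $N$ right copies. For each $i$, match the left copies of $X_i$ to the right copies uniformly at random. For each matched pair, couple both sockets with strength $J$ to a new variable $y$, and join $y$ by $H^2$ to a new socket. Summing over the new socket and absorbing the fixed weights gives $y$ a positive weight $w(y)$, which does not depend on $\mu$ or $h$. Define the positive tensor
\[T(y_1,\dots,y_m)=\sum_X\mu(X)\prod_ie^{h_iX_i+JX_iy_i}\sqrt{w(y_i)}.\]
Let $\|T\|$ be the maximum of $\Psi(u)=\langle T,u_1\otimes\dots\otimes u_m\rangle$ over unit vectors $u_i=(\cos\alpha_i,\sin\alpha_i)$, $\alpha_i\in[0,\pi/2]$. Every maximizer is interior.

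\emph{For some $h$, the maximizer is not unique.} We can write
\[\log\Psi=\log\E_\mu\exp\Bigl(\sum_i(h_i+b(\alpha_i))X_i\Bigr)+\sum_ia(\alpha_i),\]
where $a$ and $b$ are smooth functions on $[0,\pi/2]$ that do not depend on $\mu$, with $0\leq b\leq J$ and $b'>0$. If the maximizer were always unique, it would be continuous in $h$. By Brouwer's theorem, some $h$ would have $h_i+b(\alpha_i)=0$ for all $i$ at its maximizer. There the Hessian is $\mathrm{diag}(b')\Cov_\mu\mathrm{diag}(b')$ plus a bounded diagonal matrix. This has a positive eigenvalue, a contradiction.

Non-uniqueness is a semialgebraic condition, so we may fix such an $h$ with all $e^{h_i}$ algebraic. Two maximizers differ in some $\alpha_i$. Take the new sockets of type $i$ as the outputs; the factor $H^2$ gives the last assertion of the lemma. Put a field $g$ on them and let $\Phi(g)=2\log\|T\|$. At a maximizer $u$ for $g=0$, the derivative of $2\log\Psi(u)$ in $g$ is $\sum_yu_i(y)^2\E[Y\mid y]$. This differs between the two maximizers, so $\Phi$ has a kink at~$0$. As $e^\Phi$ is semialgebraic in $e^g$, its Puiseux expansions give $\Phi(g)=\Phi(0)+q_0g+q|g|+O(|g|^{1+c})$.

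\emph{The partition function $Z$ satisfies $\log Z=N\Phi(g)+O(N^{2/3})$}, after normalizing each copy of $\mu$. Let $W(n)$ be the total $T$-weight of the configurations of $N$ copies that have $n_i$ ones in coordinate $i$, and let $u^n=\prod_iu_i(0)^{N-n_i}u_i(1)^{n_i}$. Then
\[\E Z=\sum_n\frac{W(n)^2}{\prod_i\binom N{n_i}},\qquad\sum_nW(n)u^n=\Psi(u)^N,\qquad\frac1{\prod_i\binom N{n_i}}=N^{O(1)}\max_u\,(u^n)^2.\]
Hence $\E Z$ is within a polynomial factor of $\|T\|^{2N}$. The same calculation with multinomial coefficients gives $\E Z^2\leq N^{O(1)}\|T\otimes T\|^{2N}$. For non-negative matrices $U_i$ of Frobenius norm one,
\[\sum_{y,y'}T(y)T(y')\prod_iU_i(y_i,y_i')\leq\|T\|\sum_yT(y)\prod_i\|U_i(y_i,\cdot)\|_2\leq\|T\|^2,\]
so $\|T\otimes T\|\leq\|T\|^2$. By the Paley--Zygmund and Markov inequalities, $\log Z=N\Phi(g)+O(\log N)$ with probability at least $N^{-O(1)}$. A transposition in a matching changes $\log Z$ by $O(1)$, so Azuma's inequality gives the claim except with probability $e^{-\Omega(N^{1/3})}$. A union bound over a grid of values of $g$ completes the proof.
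\end{proof}

Let $\Lambda$ be a graph of maximum degree three on $n\leq N$ vertices. Let $J\in\cJ$ have $j=|J|=\Theta(N^{-1/6})$, and put $\vartheta=q/3$. Place an independent copy of the above network at each vertex. For each edge, join $\lfloor\vartheta N\rfloor$ randomly chosen outputs of its two ends by weights $e^{J(Y-q_0)(Y'-q_0)}$, using no output twice. Let $W(M)$ be the weight of the vector $M=(M_v)$, divided by the partition functions of the separate copies. Let $\tilde M_v$ be the point of $[-q,q]$ nearest to $M_v$.

\begin{lemma}\label{lem:meanfield}
With probability $1-o(1)$, every $M$ satisfies
\[\log W(M)\leq\vartheta JN\sum_{uv\in\Lambda}\tilde M_u\tilde M_v-2jN\sum_v|M_v-\tilde M_v|+O(nNj^{1+c}),\]
and, for every $s\in\{\pm1\}^n$, some $M$ with all $M_v=qs_v+O(j^c)$ satisfies
\[\log W(M)\geq\vartheta JNq^2\sum_{uv\in\Lambda}s_us_v-O(nNj^{1+c}).\]
\end{lemma}
\begin{proof}
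For one copy, \eqref{eq:mgf} with $g=\pm3j$ bounds the probability of a value $M$ by $\exp(-3jN|M-\tilde M|+O(Nj^{1+c}))$. Under the tilt $e^{jNM}$, comparing \eqref{eq:mgf} at $0$, $j$ and $2j$ shows that $M=q+O(j^c)$ with probability at least $\frac12$. So this window has untilted probability at least $\exp(-O(Nj^{1+c}))$, and similarly at $-q$.

For a fixed configuration, the logarithm of the weight of the joins has mean $\vartheta JN\sum M_uM_v+O(n)$. By Azuma's inequality, its deviation from the mean has exponential moment $e^{O(nNj^2)}$, and is less than $-nNj^2$ with probability $e^{-\Omega(nNj^2)}$. Apply Markov's inequality to the total weight for each $M$, and to the weight of the configurations with such a deviation. A union bound over the $(N+1)^n$ vectors gives the result.
\end{proof}

\begin{proposition}\label{prop:sat}
If some invertible family is strong, then $\SAT\AP\LCSP$.
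\end{proposition}
\begin{proof}
Take $J<0$. A multilinear function on a cube is maximized at a vertex, so
\[\log\sum_MW(M)=\vartheta jN\Bigl(q^2\max_s\sum_{uv\in\Lambda}(-s_us_v)+O(nj^c)\Bigr).\]
The oracle approximates the left side, by Lemma~\ref{lem:fields}. For $N$ polynomial in $n$, this determines the maximum cut of $\Lambda$.
\end{proof}

\begin{proposition}\label{prop:bis}
If some non-invertible family is strong, then $\BIS\AP\LCSP$.
\end{proposition}
\begin{proof}
Let $\Lambda$ be a single edge, $J>0$ and $\eta=j^{c/2}$. Given a large $t$, take $N$ polynomial in $t$ so that $\eta\leq t^{-10}$. We consider only the outputs of the first copy and their value $M$. By Lemma~\ref{lem:meanfield}, the two windows $|M\mp q|\leq\eta$ each have probability at least $e^{-O(Nj^{1+c})}$, and the rest has probability at most $e^{-\Omega(Nj\eta)}$. A common field of size $O(j^{1+c})$ on these outputs can therefore make either window dominate. Using the oracle and a grid search, choose such a field with $|\E M|\leq q/2$. In the resulting law $\mu$, both windows have probability at least $\frac15$, and the rest has probability at most $e^{-N^{2/3}}$.

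Let $\mu^\pm$ be $\mu$ tilted by $e^{\pm t^2M}$, which is again a network. The tilt is constant up to a factor $1+O(t^2\eta)$ on each window, and $\mu^\pm$ gives probability $1-e^{-\Omega(t^2)}$ to its own window. Every pattern $\tau$ on $t$ outputs has probability at least $e^{-O(t)}$. Hence
\[\mu(\tau)=(1+O(t^{-8}))\bigl(\alpha^+\mu^+(\tau)+\alpha^-\mu^-(\tau)\bigr),\]
where $\alpha^\pm$ are the probabilities of the windows.

Choose $t$ uncoupled outputs at random, one at a time, as terminals. Consider the marginal of a candidate under $\mu^+$, conditional on any pattern on the earlier terminals. By Lemma~\ref{lem:mono}, it lies between the values for the all-$0$ and all-$1$ patterns. Both patterns leave $M$ in its window with probability $1-e^{-\Omega(t^2)}$, so the gap between these values is $O(t^{-10})$ on average over candidates. The same holds for $\mu^-$. So, with probability $1-o(1)$, the terminals have law
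\[(1+O(t^{-8}))\Bigl(\alpha^+\bigotimes_i\mathrm{Ber}(p_i^+)+\alpha^-\bigotimes_i\mathrm{Ber}(p_i^-)\Bigr),\]
where $p_i^\pm$ are the marginals under $\mu^\pm$. The average of $p_i^+-p_i^-$ over uncoupled outputs is at least $q$, so $\Omega(t)$ terminals have $p_i^+-p_i^-\geq q/2$. We use only these. The oracle estimates all the $p_i^\pm$, and hence $\alpha^\pm$, to any inverse-polynomial accuracy.

Given a system of implications on $n$ variables, take one copy of this network per variable, and regard its mixture component as a Boolean value $s$. A fixed positive coupling $J_0$ between two terminals contributes the factor $1+(e^{J_0}-1)p(s)p'(s')$. Its logarithm has an $ss'$ coefficient bounded below by a positive constant. A field on a terminal shifts the log-odds of $s$ by any desired amount in a fixed interval around zero. So, with $t$ polynomial in $n/\epsilon$, we can cancel all unary terms and give each violated implication a factor at most $\epsilon2^{-n}$. Up to a factor that we can estimate, the partition function is then the number of solutions, with relative error $O(\epsilon)$. Apply~(B).
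\end{proof}

\section{Classifying relations}

\subsection{Reduction to one family}\label{sec:decomp}

Let $I$ be a satisfiable instance. Remove infeasible values from its lists and treat pinned variables as constants. We identify each constraint with the projection of the solution set onto its variables. All of this can be computed with a decision algorithm.

A \emph{local arc} $(x;a,b)$ is an arc in the list of $x$. If $x$ forces $y$ for tuples $\sigma,\tau$ of a constraint, we \emph{join} $(x;\sigma(x),\tau(x))$ to $(y;\sigma(y),\tau(y))$ and call $x$ and $y$ \emph{adjacent}. We may choose the witnesses $\sigma,\tau$ so that their own box omits the mixed pair of values. The connected components of local arcs are called \emph{classes}. The reverse $K^{-1}$ of a class $K$ is a class, and all the pairs of $K$ lie in one family.

By Lemma~\ref{lem:hybrid}, we may change $\sigma$ to $\tau$ at all coordinates whose arcs lie in any given union of classes. We call this \emph{switching}. In particular, the solution set is a product over the components of the adjacency graph. Assume from now on that this graph is connected and has at least two vertices.

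Say that $e\in L(x)$ \emph{covers} $(x;a,b)\in K$ if neither $(x;a,e)$ nor $(x;e,b)$ is in $K$. Necessarily $e\notin\{a,b\}$.

\begin{lemma}\label{lem:triangle}
Let $\sigma,\tau$ witness a join between arcs of $K$ at $x$ and $y$, and let $\pi$ be a tuple of the same constraint. Then $\pi(x)$ covers the first arc if, and only if, $\pi(y)$ covers the second.
\end{lemma}
\begin{proof}
Let $Y$ be the set of coordinates where the arc from $\sigma$ to $\tau$ is in $K$ and is covered by $\pi$. Switch $\sigma$ towards $\pi$ on arcs outside $K$, and then towards $\tau$ on arcs outside $K$. Switching $\sigma$ towards the result on arcs in $K$ gives $\sigma[\tau;Y]$. Symmetrically, $\tau[\sigma;Y]$ is in the constraint. So $Y$ cannot separate $x$ from $y$.
\end{proof}

Thus either all arcs of a class are covered, or none is.

\begin{lemma}\label{lem:covered}
If every class is covered, then each list has a partition into proper subsets such that the part taken by any one variable determines the parts taken by all the others.
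\end{lemma}
\begin{proof}
Call $A\subseteq L(x)$ a \emph{module} if, for each $e\notin A$, the arcs from $A$ to $e$ lie in one class. There is no non-empty proper $A$ with all arcs from $A$ to its complement in one class, since those arcs would be uncovered. It follows that the union of two intersecting proper modules is a proper module. So the maximal proper modules partition $L(x)$.

Let $x,y$ be adjacent in a constraint. For $c\in L(y)$, let $A_c$ be the set of values of $x$ compatible with $c$. If $e\notin A_c$ is compatible with $g$, then every arc from $A_c$ to $e$ is joined to $(y;c,g)$. So $A_c$ is a module. Some $A_c$ is proper, by Lemma~\ref{lem:triangle}. If some $A_{c'}$ were all of $L(x)$, every arc leaving $A_c$ would be joined to $(y;c,c')$, which we have excluded. So all $A_c$ are proper.

Let $A$ be a maximal proper module and let $A'$ be the set of values of $y$ compatible with some element of $A$. These are compatible with nothing outside $A$, so $A'$ is proper. If $g\notin A'$ is compatible with $e$, each arc from $A'$ to $g$ is joined to an arc from $A$ to $e$. So $A'$ is a module. Connectivity completes the proof.
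\end{proof}

Now let $K$ be an uncovered class. On each list, the relation $(x;a,b)\notin K$ is reflexive and transitive. Call its equivalence classes \emph{blocks}. Arcs between different blocks lie in $K\cup K^{-1}$. If $K\neq K^{-1}$, then $K$ linearly orders the blocks of each list.

We \emph{tie} a block of $x$ to a block of $y$ if arcs inside them are joined. The connected components of blocks under ties are called \emph{bundles}. A bundle is \emph{on} in a solution if the solution uses its blocks.

\begin{lemma}\label{lem:blocks}
A solution uses all blocks of a bundle or none, and every list has at least two blocks. Let $S_B$ be the set of restrictions to the variables of a bundle $B$ of the solutions in which $B$ is on. The solutions that use the same blocks as a given solution form the product of the sets $S_B$ over the bundles that are on.
\end{lemma}
\begin{proof}
Let $g(\pi,\sigma)$ be $\pi$ switched to $\sigma$ wherever they are in the same block. Let $\sigma,\tau$ witness a tie. Replacing $\tau$ by $g(\sigma,\tau)$, we may assume that they use the same blocks. For any tuple $\pi$ of the constraint, let $Y$ be the set of coordinates where $\pi$ also uses those blocks. Then $g(\sigma,g(\pi,\tau))=\sigma[\tau;Y]$ and $g(\tau,g(\pi,\sigma))=\tau[\sigma;Y]$, so $Y$ does not separate the tied coordinates. This proves the first claim.

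If one list were a single block, the same would hold for adjacent variables, and so for all variables, which is impossible. Solutions with the same blocks can be mixed along bundles, by Lemma~\ref{lem:hybrid}. The operation $g$ imports any element of $S_B$ into any solution in which $B$ is on.
\end{proof}

Fix one element of each $S_B$, and restrict the lists to the values so chosen. We call the result the \emph{reduced instance}, and identify blocks with their representatives. Then
\begin{equation}\label{eq:reduced}
Z(I)=\sum_\sigma\prod_{B\text{ on in }\sigma}|S_B|,
\end{equation}
where $\sigma$ ranges over reduced solutions. Each weight $|S_B|$ is the number of solutions of an instance obtained from $I$ by shrinking every non-singleton list.

\subsection{Weak families}\label{sec:weak}

Suppose now that $K$ lies in a weak family. In this subsection, solutions and constraints are those of the reduced instance, in which all pairs belong to that family.

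A change is \emph{improving} if it replaces each value that it changes by a $\succ$-greater one. By Lemmas \ref{lem:hybrid} and~\ref{lem:weak}(ii), if $\sigma,\tau$ are solutions, then so is the result $\mathrm{up}(\sigma,\tau)$ of changing $\sigma$ to $\tau$ wherever this is improving. An atom with support of size at least two defines bijections between its coordinates. So it is improving in one direction, and we can add gadgets that \emph{lock} its coordinates together without changing any counts or exceeding degree~$d$.

\begin{lemma}\label{lem:transfer}
Let $\tau$ be obtained from $\sigma$ by an improving change on $X$, both being solutions. If a solution $\pi$ agrees with $\sigma$ on $X$, then $\pi[\tau;X]$ is a solution.
\end{lemma}
\begin{proof}
By walking along atoms, we may assume that $(\sigma,\tau)$ and $(\sigma,\pi)$ are atoms. Their supports are disjoint. Restrict to the box of the three solutions and lock each support. Two solutions agree with $\sigma$ on $X$ so, by Lemma~\ref{lem:weak}(i), two agree with $\tau$ on~$X$.
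\end{proof}

\begin{lemma}\label{lem:allornone}
Let $(\sigma,\tau)$ be an improving atom with support $X$. A solution that agrees with $\sigma$ at some $x\in X$ does so on all of $X$.
\end{lemma}
\begin{proof}
Walk from $\sigma$ to a counterexample. By Lemma~\ref{lem:transfer}, the change on $X$ remains an atom until the walk first alters $X$. So we may assume that $(\sigma,\pi)$ is an atom whose support $Y$ meets $X$ and avoids $x$. Call a solution \emph{good} if it has the value $\tau(x)$ at $x$. In the box of $\sigma,\pi,\tau$, no good solution agrees with $\sigma$ on $Y$, because $(\sigma,\tau)$ is an atom.

Choose a good $\rho$ in this box such that the box of $\sigma,\pi,\rho$ is minimal, and restrict to the latter. By minimality, good solutions agree with $\rho$ outside $Y_2=\{y\in Y:\rho(y)\in\{\sigma(y),\pi(y)\}\}$. By Lemma~\ref{lem:weak}(i), there are at least two good solutions. If $|Y|=1$, one of them agrees with $\sigma$ on $Y$, a contradiction.

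Otherwise, write $\{\sigma,\pi\}=\{\beta,\gamma\}$ with $\gamma\succ\beta$ on $Y$. The good solution $\mathrm{up}(\rho,\gamma)$ equals $\gamma$ on $Y_2$. It arises from another good solution by changing a non-empty set $Y'\subseteq Y_2$ from $\beta$ to $\gamma$. By Lemma~\ref{lem:transfer}, this change also applies to $\beta$, so $Y'=Y$. Again, a good solution agrees with $\sigma$ on~$Y$.
\end{proof}

For an improving atom $(\sigma,\tau)$ with support $X$ of size at least two, call the partial assignment $C=\sigma|_X$ a \emph{cluster}, and write $X_C=X$. It is \emph{on} in the solutions that extend it. By the last two lemmas, two clusters that give a variable the same value coincide. Values of a variable that belong to no cluster are \emph{free}.

Let $n_y(a)$ count the solutions with $y=a$. For $(\sigma,\tau)$ as above, $n_y(\tau(y))\geq n_y(\sigma(y))$ for all $y\in X$. Suppose that equality holds throughout. Then the values of $\tau$ on $X$ also occur all together or not at all, and the change can be made in both directions in every solution. By Lemma~\ref{lem:blocks}, the arcs between these blocks can be joined only to each other. They therefore make up $K\cup K^{-1}$, and the reduced instance has just two solutions. We call this case \emph{degenerate} and exclude it.

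It follows that $\prod_yn_y(\sigma(y))$ strictly increases along improving atoms of support at least two. So their direction does not depend on the choice of representatives, and some solution uses only free values. Call such solutions \emph{configurations}, and fix one, $\omega$. A \emph{spin} is a variable with at least two free values. A configuration $\sigma$ \emph{allows} $C$ if it agrees with $\omega$ on $X_C$ and overwriting it by $C$ gives a solution.

\begin{proposition}\label{prop:model}
The following hold.
\begin{enumerate}
\item[(i)] If two clusters share a variable, then one of them, the \emph{inner} one, has its support contained in that of the \emph{outer} one. This relation is a strict partial order.
\item[(ii)] Solutions correspond bijectively, by overwriting, to pairs $(\sigma,z)$, where $\sigma$ is a configuration and $z$ is a set of clusters with disjoint supports, each allowed by $\sigma$.
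\item[(iii)] Among the configurations that allow a cluster, a given inner cluster is allowed either by all or by none.
\item[(iv)] The weight of $(\sigma,z)$ in \eqref{eq:reduced} is a constant times $\prod_uw_u(\sigma(u))\prod_{C\in z}\ell_C$. Here $u$ ranges over spins, each free block of a spin is a bundle by itself and has size $w_u(\cdot)$, and $0<\ell_C\leq|D|$.
\end{enumerate}
\end{proposition}
\begin{proof}
An atom that changes $x$ away from $C(x)$ changes all of $X_C$. So $C(x)$ forms a copyable pair with every other value of $x$, and every free value is $\succ C(x)$. We use the following fact.

$(*)$ If $C$ is on in $\pi$, and $\tau$ is a solution with $\tau(x)\succ C(x)$ for some $x\in X_C$, then $(\pi,\pi[\tau;X_C])$ is an improving atom.

To see this, walk from $\pi$ to $\mathrm{up}(\pi,\tau)$. The atom that changes $x$ starts at a cluster containing the value $C(x)$, and that cluster is $C$. Now apply Lemma~\ref{lem:transfer}.

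(i) If $C'(x)\succ C(x)$, apply $(*)$ with $C'$ on in $\tau$. This turns $C'$ on while changing only $X_C$, so $X_{C'}\subseteq X_C$ by Lemma~\ref{lem:allornone}. A cycle of such relations would give a cycle of improving atoms, which is impossible.

(ii) By $(*)$, the clusters of a solution can be replaced by the values of $\omega$, in any order. For the converse, take a minimal $z$ for which overwriting fails, and two of its members. Pin everything outside their supports, and lock each support. This realizes a corner, contradicting Lemma~\ref{lem:weak}(iii).

(iii) Let $\sigma,\sigma'$ allow $C$, and let $\sigma$ allow the inner cluster $C'$. Apply $(*)$ to $\sigma'$ overwritten by $C$ and $\sigma$ overwritten by $C'$. This shows that $\sigma'$ allows $C'$.

(iv) An atom that changes one free value to another has support of size one, so neither block is tied to another. Let $\ell_C$ be the product of the weights of the bundles in $C$, divided by that of the bundles of $\omega$ on $X_C$. To bound the numerator, return to $I$. Restrict each $y\in X_C$ to the block of $C(y)$ together with $\omega(y)$, and pin the rest to a solution with $C$ on. Fix $x\in X_C$. Exactly one solution has $x=\omega(x)$. Every $b$ in the block of $C(x)$ can serve as its representative, so $\omega(x)\succ b$, and at most one solution has $x=b$. So the numerator is at most~$|D|$.
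\end{proof}

A cluster \emph{touches} a constraint if its support meets the scope. Each constraint is touched by $O(1)$ clusters. That $\sigma$ allows $C$ is a conjunction, over the constraints $R$ touched by $C$, of the following condition: $\sigma$ agrees with $\omega$ on the variables of $X_C$ in $R$, and still satisfies $R$ when overwritten by $C$. Call $R$ \emph{active} for $C$ if some configuration violates this condition. If $R$ is not active for $C$, then it is not active for any inner cluster $C'$. Indeed, the variables of $X_C$ in $R$ then have only one free value, and $(*)$ turns any tuple of $R$ with $C$ on into the corresponding tuple with only $C'$ on in $X_C$.

With a decision algorithm we can find the clusters. A value $b$ of $x$ belongs to a cluster exactly when some other value of $x$ is $\succ b$ and $x=b$ is equivalent to an assignment to another variable. The cluster consists of all the equivalent assignments.

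\section{Sampling in a weak family}

We continue in the setting of Section~\ref{sec:weak}. Let $\mu$ be the law of $(\sigma,z)$ with the weights of Proposition~\ref{prop:model}. We call the indicator of $C\in z$ a \emph{bit}, and $\ell_C$ its \emph{activity}. Each spin also receives an \emph{actual value}, chosen uniformly from its block. Let $m$ be the number of constraints, and measure distance in the bounded-degree graph that joins constraints sharing a variable.

We shall reveal information about $(\sigma,z)$ at random constraints, sometimes leaving behind a sensor. Weakness bounds the total correlation of a function with all the sensors. As the newest sensor is no different from the others, it also bounds the rate at which variance is lost.

\subsection{Conditioned models}

A \emph{conditioned model} is obtained by fixing some bits and actual values, restricting some spins to two actual values with bounded relative weights, and decreasing some activities. In such a model, sum over the undetermined bits from the inside outwards. By Proposition~\ref{prop:model}(iii), each contributes a factor $1+\lambda_C\mathbf 1[\sigma\text{ allows }C]$, for a constant $\lambda_C\leq|D|$. Given $\sigma$, and given that all outer bits are off, an allowed bit is on with probability $\lambda_C/(1+\lambda_C)$.

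\begin{lemma}\label{lem:local}
There are constants $r$ and $c_0>0$ such that the following hold.
\begin{enumerate}
\item[(i)] Let $\sigma,\tau$ be configurations that allow a set $z$ of disjoint clusters, and let $R$ be a constraint. Some configuration in their box allows $z$, agrees with $\tau$ on $R$, and agrees with $\sigma$ outside the constraints within distance $r$ of $R$.
\item[(ii)] In a conditioned model, every feasible assignment to the spins of a constraint has probability at least $c_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Overwrite $\sigma$ and $\tau$ by $z$, and close the scope of $R$ under forcing within constraints. If two free values form a copyable pair, the improving change between them is an atom of support one, so it can be made in every solution. Such a variable cannot be interior to a forcing path. No arc is repeated among the other variables of a path, as its pair would be copyable. So paths have length at most $|D|^2+1$, and Lemma~\ref{lem:hybrid} gives (i). The modification in (i) is boundedly many-to-one and changes the weight of $\sigma$ by a bounded factor. This gives (ii).
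\end{proof}

\subsection{Observations}

We shall choose constants $k_0$, $\varepsilon$ and $\lambda_0$, in that order. Let $k_C$ be the number of constraints active for $C$. Call $C$ \emph{large} if $k_C>k_0$, and \emph{small} otherwise. Clusters outer to a large cluster are large. Say that $C$ is \emph{near} $R$ if it has an active constraint within distance $r+1$ of $R$. An \emph{observation} at $R$ has two steps, and different observations use independent randomness.
\begin{enumerate}
\item Query every large bit that touches $R$, is near $R$, or is near an active constraint of a small bit touching $R$. Whenever a queried bit is on, query all large bits near its active constraints. Report all the answers.
\item The \emph{local data} are the actual values of the spins of $R$ and the small bits touching $R$. With probability $1-\varepsilon$, report them; such an observation is \emph{exact}. Otherwise, choose and report a random pair of possible local data that differ only in one bit or only in the block of one spin. If the true data are in this pair, withhold that coordinate with probability $\varphi$, a function of its value. Report everything that is not withheld.
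\end{enumerate}
For a spin, $\varphi$ is proportional to the sensor weight $\varphi_P$ of its two values. For a bit $C$, fix a variable $x\in X_C$ in $R$. Take the sensor weight of $\{C(x),\omega(x)\}$, with the weight of $C(x)$ multiplied by $w_0/|D|$. We scale $\varphi$ to have maximum~$1$.

After any set of observations, the posterior law is a conditioned model. By step~1, it has the following property.

$(**)$ An unqueried large bit is not near any observed constraint, nor near any active constraint of a bit known to be on.

Let $X_R\in\{0,1\}$ encode the coordinate withheld at $R$, and put $X_R=0$ if there is none.

\begin{lemma}\label{lem:sensors}
In every posterior, the covariance matrix of the variables $X_R$ has norm $O(1)$.
\end{lemma}
\begin{proof}
Ignore the $X_R$ that are determined. We build a network from $I$ in which the others carry sensors. First impose everything that is known about blocks and bits, by shrinking lists.

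If a spin $u$ is withheld at $R$, the blocks of the other variables of $R$ are known. Pin their bundles to representatives, which changes all weights by a common factor, and restrict $u$ to its two actual values. The constraint $R$ is now redundant. Delete it, and attach a sensor to the freed occurrence of $u$.

If a bit $C$ is withheld at $R$, restrict the chosen variable $x$ to the copyable pair $\{C(x),\omega(x)\}$ and attach a sensor. All other clusters through $x$ are known to be off, so these restrictions affect only the activity of $C$. By the proof of Proposition~\ref{prop:model}(iv), together they multiply it by at least $1/|D|$. To match the posterior, it remains to give $C(x)$ a weight in $(0,w_0]$. Lemma~\ref{lem:weak}(i) does this to any accuracy. The claim now follows from weakness.
\end{proof}

Let $f$ be a function of the configuration with $|f|\leq1$. For a set $S$ of constraints, write $\mathrm{obs}_S$ for the observations at $S$, and put
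\[G(S)=\E\Var(f\mid\mathrm{obs}_S),\qquad s_R(S)=\E\bigl[\Cov(f,X_R\mid\mathrm{obs}_{S\cup\{R\}})^2\bigr]\quad(R\notin S).\]
Put $s_R(S)=0$ for $R\in S$. The function $G$ is non-increasing, and Lemma~\ref{lem:sensors} gives
\begin{equation}\label{eq:sum}
\sum_{R\in S}s_R(S\setminus\{R\})=O(G(S)).
\end{equation}
For a set $B$ of spins, let $\mathcal E_B=\E\Var(f\mid\text{spins outside }B)$.

\begin{lemma}\label{lem:step}
The constants $k_0,\varepsilon,\lambda_0$ can be chosen so that the following holds, with $\rho=1-\varepsilon$. For each $\delta\in(0,\frac12)$, we can construct a list $\mathcal B$ of $\mathrm{poly}(m,1/\delta)$ sets of $O(\log(1/\delta))$ spins such that, for all $R$ and $S$,
\begin{equation}\label{eq:step}
G(S)-G(S\cup\{R\})\leq O(s_R(S))+\beta+\sum_Aw(R,A)\bigl(G(S)-G(S\cup A)\bigr).
\end{equation}
Here $\beta=O(\delta+\sum_{B\in\mathcal B}\mathcal E_B)$, the sum is over sets $A$ of constraints, and the non-negative coefficients do not depend on $S$ and satisfy $\sum_Aw(R,A)|A|\rho^{-|A|}\leq\frac14$.
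\end{lemma}
\begin{proof}
Assume $R\notin S$. Fix the observations at $S$, let $\nu$ be the posterior, and subtract from $f$ its $\nu$-mean. An \emph{outcome} $o$ of an exact observation at $R$ consists of the local data and the set $\gamma$ of previously unqueried large bits that are found to be on. Put $h(o)=\E_\nu[f\mid o]$. The left side of \eqref{eq:step} is at most the expectation of $\sum_o\nu(o)h(o)^2$. Call $o$ \emph{rare} if $\gamma\neq\emptyset$, or if it has an undetermined small bit on with $\lambda_C<\lambda_0$. Otherwise, call it \emph{common}.

\smallskip\noindent\emph{Rare outcomes.} For a $\sigma$-algebra $\cF$, let $\psi=\nu(o\mid\cF)$. Then $\E_\nu[\mathbf 1_of]=\E_\nu[\mathbf 1_o(f-\E_\nu[f\mid\cF])]+\E_\nu[\psi f]$. Suppose that $\psi$ is determined by exact observations at $A\setminus S$, and let $V_A$ be the variance of the conditional mean of $f$ given these. By Cauchy--Schwarz,
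\begin{equation}\label{eq:rare}
\nu(o)h(o)^2\leq2\,\E_\nu\Var(f\mid\cF)+2(\sup\psi)V_A.
\end{equation}
Also $\nu(o)\leq\sup\psi$, and $\E V_A\leq\rho^{-|A|}(G(S)-G(S\cup A))$.

Suppose first that $\gamma=\emptyset$ and $C$ is on, with $\lambda_C<\lambda_0$. Let $\cF$ record everything except $C$ and its inner bits. Let $A$ consist of $R$ and the active constraints of $C$. If one of these is in $S$, then $C$ was withheld there and its spins are known. So $\psi$ is determined as required, $\psi\leq\lambda_0$, and the first term of \eqref{eq:rare} vanishes.

Now let $\gamma\neq\emptyset$ and $k=\sum_{C\in\gamma}k_C$. Let $B$ consist of the spins in constraints within distance $r$ of an active constraint of $\gamma$. Let $A_0$ be the set of constraints within distance $r+1$ of one. By $(**)$, $A_0$ is disjoint from $S$. Let $\cF$ record everything except $B$, the bits of $\gamma$, the undetermined small bits touching $A_0$, and all bits inner to these. Let $A$ consist of $R$, $A_0$ and the active constraints of all small bits touching $A_0$, so $|A|=O(k_0k)$.

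Given $\cF$, the law of the unrecorded coordinates depends only on spins in $A$ and bits touching $A$. The event $o$ depends in addition on the data at $R$ and on bits near $A_0$. As before, the relevant coordinates in constraints of $S$ are already known. So $\psi$ is determined by exact observations at $A\setminus S$. The first term of \eqref{eq:rare} has expectation at most $2\mathcal E_B$.

Choose $\Omega(k)$ active constraints of $\gamma$ at pairwise distance greater than $r+1$. Where $\psi>0$, no recorded bit that is on has an active constraint in $A_0$. This follows from $(**)$ and the fact that the other newly queried bits are off. So Lemma~\ref{lem:local}(i) shows that, at each chosen constraint in turn, it is feasible for the spins to disallow a member of $\gamma$. By Lemma~\ref{lem:local}(ii), $\psi\leq c_1^k$ for a constant $c_1<1$ that does not depend on $k_0$.

Step~1 starts with $O(k_0)$ queries, and a bit $C$ that is on triggers at most $\Delta k_C$ more, for a constant $\Delta$. Put $\xi=c_1^{k_0/4}$, and take $k_0$ so large that $(1+\xi)^\Delta\leq c_1^{-1/4}$. Then $c_1^{k_C/2}(1+\xi)^{\Delta k_C}\leq\xi$. By induction on the depth of the queries, the sum over all sets $\gamma$ that could ever be found from $R$ satisfies
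\begin{equation}\label{eq:count}
\sum_{\gamma\neq\emptyset}c_1^{k/2}\leq(1+\xi)^{O(k_0)}-1=O(k_0\xi).
\end{equation}
Take $\varepsilon$ so small that $\rho^{-2|A|}\leq c_1^{-k/4}$. There are $O(1)$ possible local data. So these outcomes contribute $O(k_0^2\xi)$ to $\sum_Aw(R,A)|A|\rho^{-|A|}$, which is small for large $k_0$. Those with $\gamma=\emptyset$ contribute $O(\lambda_0k_0\rho^{-2k_0-2})$, which is small for small $\lambda_0$. The same choices give $\nu(\mathrm{rare})\leq\frac12$.

We use \eqref{eq:rare} only when $c_1^{k/2}\geq\delta$. By \eqref{eq:count}, there are $O(1/\delta)$ such sets $\gamma$, and we put their sets $B$ in $\mathcal B$. The remaining rare outcomes have total probability $O(\delta)$.

\smallskip\noindent\emph{Common outcomes.} As $\sum_o\nu(o)h(o)=0$ and $\nu(\mathrm{rare})\leq\frac12$, their contribution is at most that of the rare outcomes plus the variance of $h$ given that $o$ is common. Every feasible common outcome has probability $\Omega(1)$. To see this, apply Lemma~\ref{lem:local}(ii) to $R$ and to the boundedly many active constraints of its small bits, and then sample the bits from the outside inwards.

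Any two feasible common outcomes are connected through others by changes of one coordinate. First turn off the undetermined bits, and then walk between configurations by atoms, which have support one. Changing an actual value within a block does not change $h$. Every other step $(o,o')$ is withheld with probability $\Omega(1)$, and so contributes $\Omega((h(o)-h(o'))^2)$ to $s_R(S)$. Hence the expected variance is $O(s_R(S))$.
\end{proof}

\begin{lemma}\label{lem:poincare}
Let $G_{\mathrm{all}}$ be the value of $G$ when every constraint is observed. Then $G(\emptyset)\leq m^{O(1)}(G_{\mathrm{all}}+\beta)$.
\end{lemma}
\begin{proof}
Order the constraints, and define a weighted forest. Each node $\alpha$ has a constraint $R_\alpha$, a set $T_\alpha$ and a rate $p_\alpha$. There is a root $(R,\emptyset,1)$ for each $R$. For each $A$ with $w(R_\alpha,A)>0$ and each $R\in A$, the node $\alpha$ has a child with
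\[\text{constraint }R,\qquad\text{set }T_\alpha\cup\{R'\in A:R'<R\},\qquad\text{rate }2p_\alpha w(R_\alpha,A)\rho^{-|\{R'\in A:R'>R\}|}.\]
Children with the same $A$ are \emph{siblings}. The children of $\alpha$ have total rate at most $p_\alpha/2$, so the whole forest has rate at most $2m$.

Fix $S$. Put $d_\alpha=G(S\cup T_\alpha)-G(S\cup T_\alpha\cup\{R_\alpha\})$ and $s_\alpha=s_{R_\alpha}(S\cup T_\alpha)$. Apply \eqref{eq:step} to each $d_\alpha$, and expand its last term as a telescoping sum over the children. This gives
\[\sum_\alpha p_\alpha d_\alpha\leq O\Bigl(\sum_\alpha p_\alpha s_\alpha+m\beta\Bigr)+\tfrac12\sum_\alpha p_\alpha d_\alpha.\]
Also, $G(S)-G(S\cup T_\alpha\cup\{R_\alpha\})$ is the sum of $d_{\alpha'}$ over $\alpha$ itself and the earlier siblings of $\alpha$ and of its ancestors. The nodes $\alpha$ whose sums contain a given $d_{\alpha'}$ have total rate at most $2p_{\alpha'}/(1-\rho)$. Therefore
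\begin{equation}\label{eq:drift}
\sum_\alpha p_\alpha\bigl(G(S)-G(S\cup T_\alpha\cup\{R_\alpha\})\bigr)=O\Bigl(\sum_\alpha p_\alpha s_\alpha+m\beta\Bigr).
\end{equation}

Let the nodes arrive as independent Poisson processes with these rates. Let $S_t$ be the union of the sets $T_\alpha\cup\{R_\alpha\}$ that have arrived by time $t$, and put $g(t)=\E G(S_t)$. Then $-g'(t)$ is the expectation of the left side of \eqref{eq:drift} at $S=S_t$.

By the Mecke formula for Poisson processes, $t\sum_\alpha p_\alpha\E s_\alpha$ is the expected sum of $s_\alpha$ over the arrivals, each evaluated with that arrival removed. An arrival contributes only if it is the sole source of $R_\alpha$, and then it contributes $s_{R_\alpha}(S_t\setminus\{R_\alpha\})$. By \eqref{eq:sum}, the total is $O(g(t))$. So, for a constant $a$,
\[g'(t)\geq-a\,g(t)/t-am\beta.\]
Integrating from $t_0=1/(4m)$ to $t_1$ gives $g(t_0)\leq(t_1/t_0)^a(g(t_1)+amt_1\beta)$. Now $g(t_0)\geq G(\emptyset)/2$ and $g(t_1)\leq G_{\mathrm{all}}+me^{-t_1}G(\emptyset)$. Take $t_1$ to be a sufficiently large multiple of $\log(2m)$.
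\end{proof}

\begin{proposition}\label{prop:fpras}
In a weak family, the sum \eqref{eq:reduced} has an FPRAS, given a decision algorithm and approximation oracles for the weights $|S_B|$.
\end{proposition}
\begin{proof}
When all constraints are observed, a spin is undetermined only if it is withheld at every constraint containing it. So the undetermined spins are independent, and the Efron--Stein inequality gives $G_{\mathrm{all}}\leq\sum_u\mathcal E_{\{u\}}$.

Add the singletons to $\mathcal B$. Let $Q$ be the Markov chain on configurations that chooses $B\in\mathcal B$ uniformly and resamples it. A step takes polynomial time, by enumeration. By Lemma~\ref{lem:poincare}, every $f$ with $|f|\leq1$ satisfies
\[\Var f\leq\mathrm{poly}(m,1/\delta)\,\langle f,(1-Q)f\rangle+m^{O(1)}\delta.\]
As $Q$ is positive semidefinite, $\langle Q^tf,(1-Q)Q^tf\rangle\leq1/t$. Applying the inequality to $Q^tf$ makes $\Var Q^tf$ smaller than any given inverse polynomial, for suitable polynomials $1/\delta$ and $t$. So the chain converges in total variation in polynomial time from any initial law of bounded density.

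For each $i$, delete all free blocks other than those of $\omega$ from the lists of the first $i$ spins, and let $\mu_i$ be the resulting law. All the arguments above apply to these restricted instances, with the same constants. By Lemma~\ref{lem:local}(ii), $\mu_{i+1}$ has bounded density with respect to $\mu_i$. Starting from $\omega$, we can therefore sample each $\mu_i$ in turn, and estimate the probability that its next spin agrees with $\omega$. The sum \eqref{eq:reduced} is the total weight of the pairs $(\omega,z)$ divided by the product of these probabilities. Finally, sufficiently accurate estimates of the weights have negligible effect on a run of polynomial length.
\end{proof}

\section{Complexity}

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a finite constraint language over a finite domain, and let $d\geq3$.
\begin{itemize}
\item If some family is unbalanced, or some invertible family is $d$-strong, then $\LCSP\APeq\SAT$.
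\item Otherwise, if some family is $d$-strong, then $\LCSP\APeq\BIS$.
\item Otherwise, $\LCSP$ has an FPRAS. If, in addition, every family is rectangular, it is in $\mathbf{FP}$.
\end{itemize}
\end{theorem}
\begin{proof}
The first case follows from (A) and Propositions \ref{prop:unbalanced} and~\ref{prop:sat}. Hardness in the second case is Proposition~\ref{prop:bis}. It remains to give the algorithms, so assume that we are not in the first case.

The decision problem is in $\mathbf P$. Otherwise, (C) gives a pair $\{a,b\}$ in a non-rectangular family with $(a,b)\Rightarrow(b,a)\Rightarrow(a,b)$. This family is invertible, and it is strong by Lemma~\ref{lem:weak}(ii).

We count by induction on the maximum list size. Prepare the instance as in Section~\ref{sec:decomp}, and treat each component separately by pinning the others. A component with one variable is trivial. If every class is covered, Lemma~\ref{lem:covered} expresses $Z(I)$ as a sum of at most $|D|$ counts with smaller lists. Otherwise, take an uncovered class $K$. There are three possibilities for its family.

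\smallskip\noindent\emph{The family is rectangular.} Fix a variable $x$ and a value $a$. Each other value of $x$ is connected to $a$ by at most two arcs between different blocks. So Lemma~\ref{lem:ratio} computes $Z(I)/Z(I\mid x=a)$ from counts with smaller lists. Pin $x$ to $a$ and continue.

\smallskip\noindent\emph{The family is weak.} Compute the weights in \eqref{eq:reduced} recursively. If there are only two reduced solutions, add their weights. Otherwise, the instance is not degenerate, and we apply Proposition~\ref{prop:fpras}.

\smallskip\noindent\emph{The family is strong.} Then it is not invertible, so $K$ linearly orders the blocks. By switching, the reduced constraints are closed under minimum and maximum. Encode each variable by its threshold indicators. Each constraint becomes a Boolean relation closed under $\wedge$ and $\vee$, and so is a conjunction of pins and implications.

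Compute the weights recursively, assign each to one block of its bundle, and write them as products of rational weights on the indicators. These can be simulated by implications. Indeed, every positive integer $w$ is the number of solutions of a system of $O(\log w)$ variables: adding a free variable doubles the count, and adding a variable that implies all the others adds one. Making all these variables imply $x$ gives $x=1$ weight $w$ and $x=0$ weight $1$, and the reverse is symmetric. By (B), a $\BIS$ oracle approximates the result.

\smallskip
Each level of the recursion makes polynomially many calls, at inverse-polynomial accuracy, and there are at most $|D|$ levels. The $\BIS$ oracle is used only for strong families, and nothing is approximated if all families are rectangular.
\end{proof}

For $d\geq 6$, Lemma~\ref{lem:weak} removes the reference to covariances.

\begin{corollary}\label{cor:six}
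Let $\Gamma$ be a finite constraint language over a finite domain, and let $d\geq6$.
\begin{itemize}
\item If some family is unbalanced, or some invertible family has a definable corner, then $\LCSP\APeq\SAT$.
\item Otherwise, if some corner is definable, then $\LCSP\APeq\BIS$.
\item Otherwise, $\LCSP\in\mathbf{FP}$.\qed
\end{itemize}
\end{corollary}

These conditions concern the definability of finitely many relations of arity at most three, so they can be decided by enumerating polymorphisms of bounded arity. The bound six cannot be lowered in the corollary unless $\mathbf{NP}=\mathbf{RP}$. For $\Gamma=\{\mathrm{NAND}\}$ the first condition holds, but Weitz's algorithm \cite{Wei} approximates the problem when $d=5$.

Two questions remain open here. The first is whether $d$-weakness is decidable for $d=3,4,5$. The second is the classification for $d=2$, where our constructions of equalities and fields both fail.

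\end{document}
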